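\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\TT}{\mathbf T}
\DeclareMathOperator{\size}{size}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Sparse bounds for variational Carleson operators]
{A short proof of the sparse bound for variational Carleson operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20. Secondary: 42A20, 42B25}
\keywords{Sparse domination, variational Carleson operator, endpoint estimates}

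\begin{document}

\begin{abstract}
Di Plinio, Do and Uraltsev \cite{DDU} proved that the $r$-variation Carleson
operator $C_r$, $r>2$, has a $(p,1)$ sparse bound for every $p>r'$. We give a
short proof that assumes only classical Calder\'on--Zygmund theory. It uses one
greedy selection of tiles and the John--Nirenberg inequality. It needs no density
decomposition, outer measures, L\'epingle inequality or prior bound for $C_r$.
The argument also covers $p=r'$, and shows that $C_r$ is of weak type $(r',r')$.
\end{abstract}
\maketitle

\section{Introduction and main results}

Many singular operators are controlled by sums of averages over a sparse family of
intervals, and their weighted estimates can be read off from this control. This was
found for Calder\'on--Zygmund operators by Lerner \cite{Ler}, see also Lacey
\cite{Lac}, and for Carleson's operator by Di Plinio and Lerner \cite{DL}. Our
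subject is the larger operator
\[
C_rf(x)=\sup_N\sup_{\xi_0<\dots<\xi_N}\Big(\sum_{j=1}^N\Big|
\int_{\xi_{j-1}}^{\xi_j}\widehat f(\xi)\e^{ix\xi}\dd\xi\Big|^r\Big)^{1/r},
\qquad 2<r<\infty .
\]
Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} proved that $C_r$ is bounded
on $L^p$ for $r'<p<\infty$, that it is unbounded for $p\le r'$, and that it is of
restricted weak type at $p=r'$. They decompose the phase plane according to both
energy and density, and estimate each tree by means of L\'epingle's inequality.

The sparse bound for $C_r$ is due to Di Plinio, Do and Uraltsev \cite{DDU}. Their
proof is set in the outer $L^p$ spaces of \cite{DT}, and rests on two embedding
theorems proved in \cite{DO} and \cite{Ur}. Benea and Muscalu \cite{BM1,BM2} later
gave a proof by localizing the argument of \cite{OSTTW}, keeping its two
decompositions and its tree estimate. We give a direct proof which uses none of
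these results, nor the Carleson--Hunt theorem.

Write $\la f\ra_{I,p}=(|I|^{-1}\int_I|f|^p)^{1/p}$. A collection $\mathcal S$ of
intervals is \emph{$\eta$-sparse} if there are pairwise disjoint measurable sets
$E_I\subset I$, $I\in\mathcal S$, with $|E_I|\ge\eta|I|$.

\begin{theorem}\label{thm:main}
Let $2<r<\infty$ and $r'\le p<\infty$. For all $f,g\in\mathcal C_0^\infty(\R)$
there is a $\frac12$-sparse collection $\mathcal S=\mathcal S(f,g,p)$ such that
\[
|\la C_rf,g\ra|\le K\sum_{I\in\mathcal S}|I|\la f\ra_{I,p}\la g\ra_{I,1},
\]
where $K$ depends only on $r$.
\end{theorem}

For $p>r'$ this is the main theorem of \cite{DDU}, to which we refer for its
weighted consequences. What we shall prove is the inequality
\begin{equation}\label{eq:main}
\int C_rf\,|g|\lesssim\int\M_{r'}(f,g),\qquad
\M_p(f,g)(x):=\sup_{I\ni x}\,\la f\ra_{I,p}\la g\ra_{I,1},
\end{equation}
for $f\in\mathcal C_0^\infty(\R)$ and bounded, compactly supported $g$. The
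supremum is over bounded open intervals. Implicit constants depend only on $r$.

The case $p=r'$ gives the following estimate. It is described as unknown in
\cite{DDU}, and we are not aware of a later proof.

\begin{theorem}\label{thm:weak}
If $2<r<\infty$ and $f\in\mathcal C_0^\infty(\R)$, then
$\|C_rf\|_{r',\infty}\lesssim\|f\|_{r'}$.
\end{theorem}

To deduce it from \eqref{eq:main}, let $p=r'<2$ and
$\mathrm M_pf(x)=\sup_{I\ni x}\la f\ra_{I,p}$. If $E$ is a bounded measurable
subset of $\{C_rf>\lambda,\ \mathrm M_pf\le\lambda\}$, then
$\M_p(f,\one_E)\le\min(\mathrm M_pf,\lambda)\,\mathrm M_1\one_E$. By the maximal
theorem,
\[
\lambda|E|\lesssim\|\min(\mathrm M_pf,\lambda)\|_2\|\mathrm M_1\one_E\|_2
\lesssim\big(\lambda^{2-p}\|f\|_p^p\,|E|\big)^{1/2}.
\]
Thus $|E|\lesssim\lambda^{-p}\|f\|_p^p$, and $|\{\mathrm M_pf>\lambda\}|$ obeys the
same bound.

We now describe the proof and its sources. We select segments $I\times\{b\}$ in the
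phase plane, called \emph{cuts}, and attach one dyadic martingale to each. The
increment over a frequency interval is estimated at $x$ by the maximal functions of
the martingales of those cuts that pass over $x$ \emph{at a frequency inside that
interval}. Disjoint intervals therefore use different cuts, and the $\ell^r$ sum
over the intervals is bounded by a sum over all cuts, which we integrate term by
term. This is the new point. In \cite{OSTTW} one tree may interact with many of the
intervals, which is why a variational estimate for trees is needed there.

The other ingredients are known. The selection in Lemma \ref{lem:cuts} and its
proof are a one-sided version of the energy lemma of Lacey and Thiele \cite{LT}.
Estimating partial sums pointwise, with one tree for each size and no notion of
density, goes back to Carleson \cite{Car}; see \cite{DLTT} and
\cite[Section 4]{Dem}. The closest argument of that kind is the recent short proof
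of Carleson's theorem by Fragkos and Krause \cite{FK}, which concerns the supremum
rather than the variation. Three devices of Section \ref{sec:proof} also appear
there: splitting the scales into blocks, passing to a selected frequency in each
block, and truncating $f$ at a height depending on the size. Averaging Haar
expansions over grids is an idea of Petermichl \cite{Pet}, and taking a supremum
over test functions is as in Wilson \cite{Wil}. Lemmas \ref{lem:sparse},
\ref{lem:JN} and \ref{lem:size} are standard, see \cite{CDO} for the first and
\cite{MS} for the other two, but we include their proofs. We take for granted only
the maximal inequalities of Hardy--Littlewood and Doob and the weak $(1,1)$ theorem
of Calder\'on and Zygmund.

Section \ref{sec:red} passes from $C_r$ to a dyadic model and states a local
estimate for it. Section \ref{sec:size} contains the size estimates and the
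selection of cuts. In Section \ref{sec:proof} we prove the local estimate and
deduce \eqref{eq:main}.

\section{Reduction to a dyadic model}\label{sec:red}

Since $\M_{r'}\le\M_p$ for $p\ge r'$, Theorem \ref{thm:main} follows from
\eqref{eq:main} and the next lemma.

\begin{lemma}\label{lem:sparse}
Let $1\le p<\infty$ and let $f,g$ be bounded with compact support. There is a
$\frac12$-sparse collection $\mathcal S$ with
$\int\M_p(f,g)\le64\sum_{I\in\mathcal S}|I|\la f\ra_{I,p}\la g\ra_{I,1}$.
\end{lemma}

\begin{proof}
Put $\mu(I)=\la f\ra_{I,p}\la g\ra_{I,1}$ and $\alpha=p/(p+1)\ge\frac12$. By
H\"older's inequality,
$|I|\mu(I)^\alpha=(\int_I|f|^p)^{1-\alpha}(\int_I|g|)^\alpha$ is superadditive in
$I$. Let $I$ be a component of the bounded open set
$\Omega_k=\{\M_p(f,g)>16^k\}$, $k\in\mathbb Z$. Its endpoints are not in
$\Omega_k$, so $\mu(I)\le16^k$. If $t\ge16^k$, every open interval with $\mu>t$
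that meets $I$ lies in $I$. A finite family of intervals has a disjoint subfamily
covering at least half of its union. Hence
\[
|I\cap\{\M_p(f,g)>t\}|\le2|I|(\mu(I)/t)^\alpha .
\]
Taking $t=16^k$ gives $\mu(I)\ge16^k/4$, and taking $t=16^{k+1}$ gives
$|I\cap\Omega_{k+1}|\le|I|/2$. The components of all the $\Omega_k$ thus form a
$\frac12$-sparse collection, with $E_I=I\setminus\Omega_{k+1}$. Finally,
$\int\M_p(f,g)\le\sum_k16^{k+1}|\Omega_k|$.
\end{proof}

From now on $f\in\mathcal C_0^\infty(\R)$, and $\widehat f$ is normalized by
$f(x)=\int\widehat f(\xi)\e^{ix\xi}\dd\xi$. A \emph{grid} is a translate
$\mathcal D+\tau$ of the standard dyadic grid. For an interval $J=[z_J,z_J+|J|)$,
let $h_J$ equal $1$ on its left half, $-1$ on its right half and $0$ elsewhere. A
\emph{tile} is a pair $P=(J,a)$ with $a\in\R$, identified with the rectangle
\[
J\times\big[a,\,a+|J|^{-1}\big).
\]
It \emph{lies over} $x$ if $x\in J$. Let $\Phi$ be the class of Schwartz functions
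$\phi$ with $\widehat\phi$ supported in $[\frac14,1]$ and
$|\phi(y)|+|\phi'(y)|\le(1+|y|)^{-8}$. For bounded $v$, set
\[
\phi_P(y)=\frac{\e^{iay}}{|J|}\phi\Big(\frac{y-z_J}{|J|}\Big),\qquad
Wv(P)=\sup_{\phi\in\Phi}|\la v,\phi_P\ra| .
\]
If $m$ is smooth and supported in $[\frac14,1]$, then
\begin{equation}\label{eq:mult}
\Big|\int\widehat f(\xi)\,m\big(|J|(\xi-a)\big)\e^{ix\xi}\dd\xi\Big|
\lesssim\|m\|_{C^8}\,Wf(J,a),\qquad x\in J.
\end{equation}
Indeed, the integral is $\e^{iax}\la f,\phi_P\ra$ for
$\phi(y)=\frac1{2\pi}\int\overline{m(s)}\e^{is(y-\sigma)}\dd s$, where
$\sigma=(x-z_J)/|J|\in[0,1)$.

Fix a smooth real function $\chi$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on
$[\frac34,\infty)$. Then $\psi(s)=\chi(s)-\chi(2s)$ is supported in
$[\frac14,\frac34]$. On that interval
\[
H(s)=\int h_{[0,1)}(y)\e^{-isy}\dd y=\frac{(1-\e^{-is/2})^2}{is}
\]
does not vanish. Put $\rho=\psi/H$, extended by zero, and
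\[
c(J,a)=\int\widehat f(\xi)\,\rho\big(|J|(\xi-a)\big)\e^{iz_J(\xi-a)}\dd\xi .
\]
By \eqref{eq:mult}, $|c(J,a)|\lesssim Wf(J,a)$.

Let $\J$ be a subset of a grid with finitely many lengths, and let $\Xi\subset\R$
be finite. For $P=(J_0,a)\in\J\times\Xi$ and $x\in J_0$, define
\[
U_Pf(x)=Wf(P)+\Big|\sum_{J\in\J,\ J\supset J_0}c(J,a)h_J(x)\Big| .
\]
The model operator is
\[
V_{\J,\Xi}f(x)=\max\Big(\sum_jU_{P_j}f(x)^r\Big)^{1/r},
\]
the maximum being over all families, possibly empty, of pairwise disjoint tiles
$P_j\in\J\times\Xi$ lying over $x$. Fix finite sets $\Xi_N$ increasing to
$\mathbb Q$. We write $V_{N,\tau}$ for the model with $\Xi=\Xi_N$ and
$\J=\{J\in\mathcal D+\tau:2^{-N}\le|J|\le2^N\}$.

\begin{lemma}\label{lem:model}
For every $x\in\R$,
\[
C_rf(x)\lesssim\liminf_{N\to\infty}\,2^{-N}\int_0^{2^N}
\big(V_{N,\tau}f(x)+V_{N,\tau}\bar f(x)\big)\dd\tau .
\]
\end{lemma}

\begin{proof}
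By continuity it suffices to consider finitely many disjoint frequency intervals
$(a_j,b_j)$ with rational endpoints. We may assume that
$\beta_j=\ell_j(b_j-a_j)\in[1,\frac32]$ for some $\ell_j\in2^{\mathbb Z}$: if an
interval lacks this property then its three thirds have it, and trisecting costs a
factor of at most $3$. The function $m_j(s)=1-\chi(s)-\chi(\beta_j-s)$ is then
supported in $[\frac14,1]$, with $\|m_j\|_{C^8}\lesssim1$. The series
$\sum_{k\ge0}\psi(2^ks)$ converges boundedly to $\chi(s)\one_{s>0}$. Hence, with
$t$ running over $2^{\mathbb Z}$,
\begin{equation}\label{eq:split}
\one_{(a_j,b_j)}(\xi)=m_j\big(\ell_j(\xi-a_j)\big)
+\sum_{t\ge\ell_j}\psi\big(t(\xi-a_j)\big)
+\sum_{t\ge\ell_j}\psi\big(t(b_j-\xi)\big).
\end{equation}
Since $t^{-1}\int\e^{iz\eta}h_{[z,z+t)}(x)\dd z=\e^{ix\eta}H(t\eta)$, for
$t\le2^N$ we have
\[
2^{-N}\int_0^{2^N}\sum_{J\in\mathcal D+\tau,\ |J|=t}c(J,a)h_J(x)\dd\tau
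=\e^{-iax}\int\widehat f(\xi)\psi\big(t(\xi-a)\big)\e^{ix\xi}\dd\xi .
\]
Take $N$ large and truncate the sums in \eqref{eq:split} at $t=2^N$. Let
$P_j=(J_j,a_j)$, where $x\in J_j\in\mathcal D+\tau$ and $|J_j|=\ell_j$. By the last
identity and \eqref{eq:mult}, the first two terms of \eqref{eq:split} contribute at
most a constant times the average in $\tau$ of $U_{P_j}f(x)$. The tiles $P_j$ are
disjoint, because $a_j+\ell_j^{-1}\le b_j$. By Minkowski's inequality, the $\ell^r$
norm of these contributions is controlled by the average of $V_{N,\tau}f(x)$.
Complex conjugation turns the contribution of the third term into that of the
second term for $\bar f$ and the intervals $(-b_j,-a_j)$. Now let $N\to\infty$,
using $\widehat f\in L^1$.
\end{proof}

The main estimate involves the averages with tails
\[
[v]_{J,q}=\Big(\frac1{|J|}\int|v|^qw_J\Big)^{1/q},\qquad
w_J(y)=\Big(1+\frac{(y-z_J)^2}{|J|^2}\Big)^{-2}.
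\]

\begin{proposition}\label{prop:main}
Let $Q$ be an interval of a grid, let $\J$ be a finite collection of dyadic
subintervals of $Q$ with $Q\in\J$, and let $\Xi$ be finite. Then
\[
\la V_{\J,\Xi}f\ra_{Q,r}\lesssim\max_{J\in\J}\,[f]_{J,r'} .
\]
\end{proposition}

\section{Localized size estimates}\label{sec:size}

Fix $Q,\J,\Xi$ as in Proposition \ref{prop:main}. In this section $v$ and $v_0$ are
bounded functions. We begin with the John--Nirenberg inequality.

\begin{lemma}\label{lem:JN}
For $J\in\J$ let $u_J$ vanish off $J$ and be constant on each half of $J$. Put
\[
u_I^*=\max_{t>0}\Big|\sum_{J\in\J,\ J\subset I,\ |J|\ge t}u_J\Big| .
\]
If $|\{u_I^*>\lambda\}|\le|I|/4$ for all $I\in\J$, then
$\la u_I^*\ra_{I,q}\le K_q\lambda$ for all $I\in\J$ and $1\le q<\infty$.
\end{lemma}

\begin{proof}
The hypothesis forces $|u_J|\le\lambda$. It also extends to every dyadic interval,
by considering the maximal members of $\J$ inside it. For $k\ge0$, the set
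$\{u_I^*>2k\lambda\}$ is the union of the maximal dyadic intervals $L$ on which the
constant $|\sum_{L\subsetneq J\subset I}u_J|$ exceeds $2k\lambda$. By maximality,
$u_I^*\le(2k+1)\lambda+u_L^*$ on $L$. So $\{u_I^*>2(k+1)\lambda\}$ fills at most a
quarter of each $L$, and $|\{u_I^*>2k\lambda\}|\le4^{-k}|I|$ by induction.
\end{proof}

The \emph{size} of a set of tiles $\PP\subset\J\times\Xi$ is
\begin{equation}\label{eq:size}
\size(v,\PP)=\max_{(I,a)\in\J\times\Xi}
\Big(\frac1{|I|}\sum_{J\subset I:\ (J,a)\in\PP}|J|\,Wv(J,a)^2\Big)^{1/2}.
\end{equation}
It is subadditive in $v$, increasing in $\PP$, and dominates $Wv$ on $\PP$.

We shall localize by multiplying wave packets by polynomials. Let $P=(J,a)$,
$J\subset I$, $\phi\in\Phi$ and $\kappa\in\{\frac12,1\}$. Then $w_I^{-\kappa}$ is a
polynomial in $(y-z_J)/|J|$ of degree at most $4$ with bounded coefficients.
Therefore
\begin{equation}\label{eq:poly}
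w_I^{-\kappa}\phi_P=\widetilde\phi_P,\qquad
|\widetilde\phi(y)|+|\widetilde\phi{}'(y)|\lesssim(1+|y|)^{-4},
\end{equation}
and the Fourier transform of $\widetilde\phi_P$ still vanishes outside the open
interval
\[
\omega_P=\Big(a+\frac1{4|J|},\ a+\frac1{|J|}\Big).
\]
Below, $\phi$ may vary with $P$. Two such packets, attached to $P=(J,a)$ and
$P'=(J',a')$, are orthogonal unless $\omega_P$ meets $\omega_{P'}$. In any case,
\begin{equation}\label{eq:gram}
|J||J'|\,|\la\widetilde\phi_P,\widetilde\phi_{P'}\ra|
\lesssim\int w_Jw_{J'}\lesssim\int_{J'}w_J\qquad\text{if }|J'|\le2|J|.
\end{equation}

\begin{lemma}\label{lem:size}
There is an absolute constant $K_0$ such that
\[
\size(v,\J\times\Xi)\le K_0\max_{J\in\J}\,[v]_{J,1}.
\]
\end{lemma}

\begin{proof}
Fix $a\in\Xi$. Modulating $v$, we may assume $a=0$. For each $P=(J,0)$ choose
$\phi\in\Phi$ with $|\la v,\phi_P\ra|\ge\frac12Wv(P)$. Given $I\in\J$, let
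$\widetilde\phi_P=w_I^{-1}\phi_P$ and consider
\[
T\colon F\longmapsto
\big(\la F,\widetilde\phi_{(J,0)}\ra\one_J\big)_{J\in\J,\ J\subset I}.
\]
Packets whose lengths differ by a factor of $4$ or more are orthogonal. By
\eqref{eq:gram} and Schur's test, $T\colon L^2\to L^2(\ell^2)$ has norm $O(1)$. By
\eqref{eq:poly}, its kernel $k$ satisfies
\[
\|\partial_yk(x,y)\|_{\ell^2}\lesssim\sum_{J\ni x}|J|^{-2}w_J(y)\lesssim|x-y|^{-2}.
\]
The Calder\'on--Zygmund theorem \cite[Chapter I]{St} states that these two bounds
imply $\|TF\|_{L^{1,\infty}(\ell^2)}\lesssim\|F\|_1$. Take $F=vw_I$. It follows that
the functions $u_J=Wv(J,0)^2\one_J$ satisfy the hypothesis of Lemma \ref{lem:JN}
with $\lambda\lesssim\max_J[v]_{J,1}^2$. The conclusion for $q=1$ is our claim.
\end{proof}

A \emph{cut} is a pair $(I,b)\in\J\times\Xi$, pictured as the segment
$I\times\{b\}$. It \emph{crosses} the tile $(J,a)$ if
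\[
J\subset I\qquad\text{and}\qquad a\le b<a+|J|^{-1}.
\]
In that case it also crosses $(J',a)$ for every $J'\subset J$.

\begin{lemma}\label{lem:cuts}
Let $\delta>0$, and suppose that $\size(v,\PP)\le2\delta$ and
$\size(v-v_0,\PP)\le\delta/2$. There is a set $\CC$ of cuts with
\[
\sum_{(I,b)\in\CC}|I|\lesssim\delta^{-2}\int|v_0|^2w_Q
\]
such that the set $\PP'$ of tiles of $\PP$ crossed by no cut of $\CC$ has
$\size(v,\PP')\le\delta$.
\end{lemma}

\begin{proof}
As long as the remaining tiles have size greater than $\delta$, consider the pairs
$(I,a)$ for which the expression in \eqref{eq:size} exceeds $\delta$, and choose
one with $a$ largest. Call it $(I_k,a_k)$, and let $\TT_k$ be the set of remaining
tiles $(J,a_k)$ with $J\subset I_k$. Add $(I_k,a_k)$ to $\CC$ and discard all the
tiles it crosses, which include those of $\TT_k$. The process stops, the sets
$\TT_k$ are disjoint, and $a_1\ge a_2\ge\cdots$. It remains to bound $\sum_k|I_k|$.
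Below, $P=(J,a_k)\in\TT_k$ and $P'=(J',a_l)\in\TT_l$ denote selected tiles.

\emph{Geometry.} We claim that
\begin{equation}\label{eq:sep}
\omega_P\cap\omega_{P'}\ne\varnothing\ \text{ and }\ J'\subset I_k
\quad\Longrightarrow\quad l\le k\ \text{ and }\ |J|\le2|J'| .
\end{equation}
Since the two frequency intervals meet, $a_k<a_l+|J'|^{-1}$. If $l>k$ then
$a_l\le a_k$, and $P'$ would have been discarded at step $k$. So $l\le k$ and
$a_l\ge a_k$. Now $a_l+(4|J'|)^{-1}<a_k+|J|^{-1}$ gives $|J|<4|J'|$, which proves
\eqref{eq:sep}.

By \eqref{eq:sep}, if $J\times\omega_P$ meets $J'\times\omega_{P'}$, then
$|J|$ and $|J'|$ are within a factor of $2$, and they are equal only if $P=P'$. So
no point lies in more than two of these rectangles. Fix $P$. If $|J'|\le2|J|$ and
$\omega_{P'}$ meets $\omega_P$, then $\omega_{P'}$ contains one of four points: the
endpoints of $\omega_P$ and its points of trisection. Consequently
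\begin{equation}\label{eq:overlap}
\sum_{P':\ |J'|\le2|J|,\ \omega_{P'}\cap\omega_P\ne\varnothing}\one_{J'}\le8 .
\end{equation}

\emph{Orthogonality.} Put $d_P=Wv_0(P)$ and $E=\sum_P|J|d_P^2$. The hypotheses and
the selection rule give
\[
d_P\le3\delta,\qquad\delta^2\sum_k|I_k|\le4E .
\]
For each $P$ choose $\phi\in\Phi$ with $\la v_0,\phi_P\ra\ge d_P/2$. Let
$\widetilde\phi_P=w_Q^{-1/2}\phi_P$ and $G=\sum_P|J|d_P\widetilde\phi_P$. Then
$E\le2\|v_0w_Q^{1/2}\|_2\|G\|_2$, so it suffices to prove $\|G\|_2^2\lesssim E$.

Expand the square. Only pairs with $\omega_P\cap\omega_{P'}\ne\varnothing$
contribute. For those with $|J|/2\le|J'|\le2|J|$, use
$2d_Pd_{P'}\le d_P^2+d_{P'}^2$ and symmetry. By \eqref{eq:gram} and
\eqref{eq:overlap}, they contribute at most a constant times
$\sum_Pd_P^2\int w_J\lesssim E$. For the other pairs we may assume
$|J'|\le|J|/4$. Then $J'$ is disjoint from $I_k$, by \eqref{eq:sep}. Again by
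\eqref{eq:gram} and \eqref{eq:overlap}, they contribute at most a constant times
\[
\delta^2\sum_k\sum_{J\subset I_k}\int_{\R\setminus I_k}w_J
\lesssim\delta^2\sum_k|I_k|\lesssim E .
\]
Here we used that the dyadic intervals $J\subset I_k$ of a given length $t$
contribute $O\big(t\sum_{j\ge1}j^{-3}\big)$ to the inner sum.
\end{proof}

\section{Proofs of Proposition \ref{prop:main} and Theorem \ref{thm:main}}
\label{sec:proof}

Throughout this section $p=r'\in(1,2)$, and $f$ is not identically zero.

\subsection{The local estimate}
We prove Proposition \ref{prop:main}, normalizing $\max_{J\in\J}[f]_{J,p}=1$.

\subsubsection{Construction of the cuts}
Set
\[
\PP_0=\J\times\Xi,\qquad\delta_n=2^{1-n}K_0,\qquad
f_n=f\one_{\{|f|^{p-1}\le2^n\}} .
\]
H\"older's inequality gives $[f]_{J,1}\le2$ for $J\in\J$, and we have
$|f-f_n|\le2^{-n}|f|^p$. By Lemma \ref{lem:size},
\[
\size(f,\PP_0)\le\delta_0,\qquad\size(f-f_n,\PP_0)\le\delta_n/2 .
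\]
For $n=1,2,\dots$ apply Lemma \ref{lem:cuts} to $\PP_{n-1}$, with $v=f$, $v_0=f_n$
and $\delta=\delta_n$. We obtain sets of cuts $\CC_n$ such that the set $\PP_n$ of
tiles crossed by no cut of $\CC_1\cup\dots\cup\CC_n$ has
$\size(f,\PP_n)\le\delta_n$. Since $r>2$ and $2-(p-1)(r-2)=p$,
\begin{equation}\label{eq:count}
\sum_{n\ge1}\delta_n^r\sum_{(I,b)\in\CC_n}|I|
\lesssim\int|f|^2w_Q\sum_{n\ge1:\ 2^n\ge|f|^{p-1}}2^{-n(r-2)}
\lesssim\int|f|^pw_Q\le|Q| .
\end{equation}
No cut is selected twice, so only finitely many $\CC_n$ are nonempty.

Given $\gamma=(I,b)\in\CC_n$, let $u_J=c(J,b)h_J$ if $(J,b)\in\PP_{n-1}$, and
$u_J=0$ otherwise. In the notation of Lemma \ref{lem:JN}, put
\[
Y_\gamma=\one_I+\delta_n^{-1}u_I^* .
\]
The $u_J$ are multiples of Haar functions. Doob's inequality and the bound on
$\size(f,\PP_{n-1})$ give $\|u_L^*\|_2^2\lesssim\delta_n^2|L|$ for all $L\in\J$. By
Chebyshev's inequality and Lemma \ref{lem:JN},
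\begin{equation}\label{eq:Y}
\int Y_\gamma^{2r}\lesssim|I| .
\end{equation}

The proposition now follows from a pointwise estimate, proved below.

\begin{lemma}\label{lem:point}
If $P\in\PP_0$ lies over $x$, then
\[
U_Pf(x)^r\lesssim\sum_{n\ge1}\delta_n^r
\sum_{\gamma\in\CC_n:\ \gamma\text{ crosses }P}Y_\gamma(x)^{2r}.
\]
\end{lemma}

Indeed, if a cut $(I,b)$ crosses a tile lying over $x$, that tile contains the
point $(x,b)$. So each cut crosses at most one member of a disjoint family of tiles
over $x$, and
\[
(V_{\J,\Xi}f)^r\lesssim\sum_{n\ge1}\delta_n^r\sum_{\gamma\in\CC_n}Y_\gamma^{2r}.
\]
By \eqref{eq:Y} and \eqref{eq:count}, the right side has integral $O(|Q|)$. This is
Proposition \ref{prop:main}.

\subsubsection{Proof of Lemma \ref{lem:point}}
Let $P=(J_0,a)$. Divide the intervals occurring in $U_Pf$ into the blocks
\[
\mathcal B_n=\{J\in\J:J\supset J_0,\ (J,a)\in\PP_{n-1}\setminus\PP_n\},
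\qquad n\ge1 .
\]
On $\mathcal B_n$ we have $Wf(J,a)\le2\delta_n$. If $J\supset J_0$ is in no block,
then $(J,a)$ belongs to every $\PP_n$, so $Wf(J,a)=c(J,a)=0$. We claim that for
each nonempty block $\mathcal B_n$ there is a cut $\gamma_n\in\CC_n$ crossing $P$
such that
\begin{equation}\label{eq:block}
\Big|\sum_{J\in\mathcal B_n}c(J,a)h_J(x)\Big|\lesssim\delta_nY_{\gamma_n}(x).
\end{equation}

Let $J_-$ and $J_+$ be the smallest and largest members of $\mathcal B_n$. Choose
$\gamma_n=(I,b)\in\CC_n$ crossing $(J_+,a)$. Then $\gamma_n$ crosses $P$, we have
$0\le b-a<|J_+|^{-1}$, and $Y_{\gamma_n}(x)\ge1$. Since crossing passes to
subintervals, every $J\in\J$ with $J_-\subset J\subset J_+$ belongs to
$\mathcal B_n$. Thus $\mathcal B_n$ consists of
\[
\mathcal B'=\{J\in\J:x\in J,\ 2|J_-|\le|J|\le|J_+|/4\}
\]
and at most three further intervals, which contribute $O(\delta_n)$ to
\eqref{eq:block}.

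On $\mathcal B'$ we replace $a$ by $b$. For $J\in\mathcal B'$ put
$\theta=(b-a)|J|\in[0,\frac14]$ and $\rho_\sigma(s)=\rho(s)\e^{-i\sigma s}$, where
$\sigma=(x-z_J)/|J|$. The function $m=\rho_\sigma-\rho_\sigma(\cdot-\theta)$ is
supported in $[\frac14,1]$, and $\|m\|_{C^8}\lesssim\theta$. For this $m$,
\eqref{eq:mult} reads
\[
\big|\e^{iax}c(J,a)-\e^{ibx}c(J,b)\big|\lesssim\theta\,Wf(J,a)
\lesssim\delta_n\frac{|J|}{|J_+|}.
\]
These errors sum to $O(\delta_n)$.

Next, $(J,b)\in\PP_{n-1}$ for every $J\in\mathcal B'$. To see this, note that
\[
\big[b,\,b+|J|^{-1}\big)\subset\big[a,\,a+|J_-|^{-1}\big).
\]
So any cut crossing $(J,b)$ also crosses $(J_-,a)$, and the latter tile belongs to
$\PP_{n-1}$. As $J_+\subset I$, the sum $\sum_{J\in\mathcal B'}c(J,b)h_J(x)$ is
therefore a difference of two of the partial sums defining $u_I^*(x)$. Its modulus
is at most $2\delta_nY_{\gamma_n}(x)$, which proves \eqref{eq:block}.

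Finally, let $n$ run over the indices of the nonempty blocks. If there are none,
$U_Pf(x)=0$. Otherwise put $B=\max_n\delta_nY_{\gamma_n}(x)^2$. For each such $n$,
$\delta_n\le B$ and $\delta_nY_{\gamma_n}(x)\le(\delta_nB)^{1/2}$. The term $Wf(P)$
vanishes unless $J_0$ lies in some $\mathcal B_n$, and it is then at most
$2\delta_n$. Hence
\[
U_Pf(x)\lesssim\sum_n\delta_nY_{\gamma_n}(x)
\le B^{1/2}\sum_{n:\ \delta_n\le B}\delta_n^{1/2}\lesssim B .
\]
Since $B^r$ is one of the terms on the right side of the lemma, we are done. \qed

\subsection{The stopping time argument}
We now deduce \eqref{eq:main} by the usual construction of principal intervals. By
Lemma \ref{lem:model} and Fatou's lemma, it suffices to prove
\begin{equation}\label{eq:final}
\int_{Q_0}V_{N,\tau}f\,|g|\lesssim\int_{Q_0}\M_p(f,g)
\end{equation}
for all $N,\tau$ and every $Q_0\in\mathcal D+\tau$ of length $2^N$. Let $\J_0$
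consist of the dyadic subintervals of $Q_0$ of length at least $2^{-N}$. We drop
$\Xi_N$ from the notation, so that $V_{N,\tau}f=V_{\J_0}f$ on $Q_0$.

For $Q\in\J_0$, let $\mathcal I_Q$ be the set of maximal intervals $J\in\J_0$,
$J\subset Q$, for which
\[
[f]_{J,p}>A[f]_{Q,p}\qquad\text{or}\qquad\la g\ra_{J,1}>A\la g\ra_{Q,1}.
\]
If $J\subset Q$, then $|J|^{-1}w_J\lesssim|Q|^{-1}w_Q$ outside $3Q$, so that
\[
[f]_{J,p}^p\lesssim\inf_J\mathrm M_1(|f|^p\one_{3Q})+[f]_{Q,p}^p .
\]
By the maximal theorem we can fix $A=A(r)>1$ so that
$E_Q=Q\setminus\bigcup\mathcal I_Q$ has measure at least $|Q|/2$. Let $\mathcal Q$
be the smallest family that contains $Q_0$ and contains $\mathcal I_Q$ whenever it
contains $Q$. For $Q\in\mathcal Q$, let $\J_Q$ consist of the $J\in\J_0$ that lie
in $Q$ but in no member of $\mathcal I_Q$. As $Q$ runs over $\mathcal Q$, the sets
$E_Q$ are disjoint and the collections $\J_Q$ partition $\J_0$. Moreover,
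\begin{equation}\label{eq:subadd}
V_{\J_0}f\le\sum_{Q\in\mathcal Q}V_{\J_Q}f .
\end{equation}
Indeed, given disjoint tiles $(J_j,a_j)$ over $x$ and given $Q$, replace each $J_j$
by the smallest member of $\J_Q$ containing it, omitting $j$ if there is none. The
frequency intervals shrink, so the tiles stay disjoint, and \eqref{eq:subadd}
follows from the triangle inequality in $\ell^r$.

The function $V_{\J_Q}f$ vanishes off $Q$. The maximal dyadic intervals
$L\subset Q$ not belonging to $\J_Q$ partition $Q$. Every $J\in\J_Q$ that meets
such an $L$ contains it strictly, so $V_{\J_Q}f$ is constant on $L$. The parent of
$L$ belongs to $\J_Q$, so $\la g\ra_{L,1}\le2A\la g\ra_{Q,1}$. Proposition
\ref{prop:main} now gives
\[
\int V_{\J_Q}f\,|g|\le2A\la g\ra_{Q,1}\int_QV_{\J_Q}f
\lesssim|Q|\,[f]_{Q,p}\la g\ra_{Q,1}.
\]
Since $w_Q\lesssim\sum_{k\ge1}2^{-4k}\one_{2^kQ}$ and $p<2$,
\[
[f]_{Q,p}^p\la g\ra_{Q,1}^p
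\lesssim\sum_{k\ge1}2^{(p-3)k}\la f\ra_{2^kQ,p}^p\la g\ra_{2^kQ,1}^p
\lesssim\inf_Q\M_p(f,g)^p .
\]
Therefore $\int V_{\J_Q}f\,|g|\lesssim\int_{E_Q}\M_p(f,g)$. Summing over
$Q\in\mathcal Q$ yields \eqref{eq:final}. This proves \eqref{eq:main}, and with it
Theorems \ref{thm:main} and \ref{thm:weak}. \qed

\end{document}
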